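# Reality of the SU(n) Bethe roots and of PT-symmetric spectra via totally positive chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first half of this paper concerns closed chains of totally positive links. We prove a complex form of the variation diminishing property. It implies that two-term differential equations of any order with a single-well potential have only real and simple eigenvalues, although they are not self-adjoint. The second half applies this to two models. We prove the conjecture of Dorey, Dunning and Tateo that the ground state Bethe roots of the $SU(n)$ ODE/IM correspondence are positive and simple, for every $n$ and at every level. We also show that $V(p)+\Psi(ix)$ has only real eigenvalues when $V$ is a confining single well and $\Psi$ is a real-rooted polynomial, under mild conditions at infinity. This contains the Bessis–Zinn-Justin operator $p^2+ix^3$. Lie algebras of other types are not treated.

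## 1. Introduction

Reality of the spectrum is automatic for self-adjoint problems and is usually hard to establish for any other kind. A famous instance is $p^2+ix^3$, for which it was conjectured by Bessis and Zinn-Justin (see [BB]) and proved by Dorey, Dunning and Tateo [DDT2]. That proof goes through the ODE/IM correspondence [DT1, BLZ]. The eigenvalues of a radial Schrödinger operator with potential $x^{2M}$ solve the Bethe equations of an integrable model, and they are real because the radial problem is self-adjoint.

In higher rank [DT2, Su, DDT1, BHK] the Schrödinger equation is replaced by
$$\prod_{j=0}^{n-1}(g_j-x\partial_x)\,\psi=x^n\,(x^{nM}-E)\,\psi ,\qquad g_0<\dots<g_{n-1}.\tag{1.1}$$
Connection problems between $0$ and $\infty$ define entire functions $Q^{(1)}(E),\dots,Q^{(n-1)}(E)$. The zeros of $Q^{(k)}$ solve the $SU(n)$ Bethe equations
$$\prod_{l=1}^{n-1}\frac{Q^{(l)}(\Omega^{C_{kl}/2}E)}{Q^{(l)}(\Omega^{-C_{kl}/2}E)}=-e^{i\gamma_k},\qquad \Omega=e^{\frac{2\pi iM}{M+1}},\tag{1.2}$$
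where $C$ is the Cartan matrix and the twists $\gamma_k$ depend on $g$.

These zeros are expected to be the Bethe roots of the ground state, and hence to be positive and simple. This was put forward for $n=3$ in [DT2] and for general $n$ in [DDT1]. It is the hypothesis under which (1.2) is converted into nonlinear integral equations, and it is supported by numerical evidence. We call it the *reality conjecture*. For $n\ge3$ the connection problems are not self-adjoint, apart from special cases with $n=2k$. We know of no proof, even for $\psi'''+(x^{3M}-E)\psi=0$.

A structure related to (1.1) appears in the treatment of the Cauchy matrix chain by Bertola and Bothner [BeBo]. They verify positivity on one link and carry it along the chain (their Proposition 2.2). Their local model is the factorized Meijer G equation $\prod_\ell(\zeta\partial_\zeta+a_{1\ell})f=-\zeta f$, which they pair with its adjoint through the bilinear concomitant.

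At $E=0$, equation (1.1) is that Meijer G equation after a change of variables. We regard (1.1) as a closed chain of $n$ totally positive links, of which only the last contains $E$. For complex $E$ the last link is a positive link combined with a rotation. The new ingredient is a quantity that no positive link can increase, and that a rotation changes by at most its angle.

We shall:

1. show that a totally nonnegative matrix plus a single-well diagonal has real spectrum (Theorem 2.2);
2. prove reality and simplicity for closed differential chains of any length (Theorem 2.4);
3. deduce the reality conjecture (Theorem 2.5);
4. deduce reality for a class of PT-symmetric operators with general kinetic term (Theorem 2.6).

## 2. Statement of results

### 2.1. Part I: general structure

**Definition 2.1.** A real function $q$ on $\mathbb R$, or a finite real sequence, is a *single well* if it is bounded below, nonincreasing to the left of some point, and nondecreasing to its right. Either part may be empty.

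The mechanism is simplest for matrices. Recall that a matrix is totally nonnegative if all its minors are nonnegative.

**Theorem 2.2.** *If $B$ is a totally nonnegative $m\times m$ matrix and $q_1,\dots,q_m$ is a single well, then all eigenvalues of $B+\operatorname{diag}(q)$ are real.*

For example, $B$ may be the Cauchy chain weight $\eta_p$ of [BeBo] evaluated at increasing nodes. The shape of $q$ matters. The totally nonnegative matrix with rows $(1,1,0)$, $(1,1,1)$, $(1,1,1)$ and $q=(0,1,0)$ give the characteristic polynomial $\lambda^3-4\lambda^2+3\lambda-1$, whose discriminant is $-31$.

Now fix $n\ge2$, a level $1\le k\le n-1$ and real numbers $g_0,\dots,g_{n-1}$. Put $\varepsilon=(-1)^{k-1}$. Let $\rho>0$ be continuous on $\mathbb R$ and let $q$ be a continuous single well. We study
$$\prod_{j=0}^{n-1}(g_j-\partial_t)\,\psi=\varepsilon\,w\,\psi,\qquad w(t)=\rho(t)\,(q(t)-E).\tag{2.1}$$
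With $y_0=\psi$ and $y_{j+1}=(g_j-\partial_t)y_j$, this is the closed chain $y'=A(t)y$ given by
$$y_j'=g_jy_j-y_{j+1}\quad(0\le j\le n-2),\qquad y_{n-1}'=g_{n-1}y_{n-1}-\varepsilon w\,y_0 .\tag{2.2}$$

Call an end $t=\pm\infty$ *irregular* if $\rho$ and $q$ are $C^1$ near it, and if $W=(\rho q)^{1/n}$ satisfies
$$q\to+\infty,\qquad W\to+\infty,\qquad W'=o(W^2)$$
there. Near such an end, $S$ denotes a primitive of $W$. Put
$$J_k=\Big(\cos\tfrac{\pi(k+1)}n,\ \cos\tfrac{\pi(k-1)}n\Big).$$

**Definition 2.3.** We always assume that $+\infty$ is irregular. Let $\mathcal Y_+(E)$ be the space of solutions with $\psi=O(e^{-\kappa S})$ as $t\to+\infty$, where $\kappa\in J_k$. At $-\infty$ we assume one of the following three cases, and define $\mathcal Y_-(E)$ accordingly.

- **(I)** The end is irregular. The condition is $\psi=O(e^{-\kappa S})$, where $\kappa\in J_k$.
- **(F)** We have $g_0\le\dots\le g_{n-1}$, $g_{k-1}<g_k$, $\rho\to0$ and $\rho q\to0$. The condition is $\psi=O(e^{\kappa t})$, where $g_{k-1}<\kappa<g_k$.
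- **(R)** We have $g_0<\dots<g_{n-1}$, and near $-\infty$ the function $q$ is strictly monotone and $e^{(g_0-g_{n-1})t}\rho(1+|q|)$ is integrable. A set $I\subset\{0,\dots,n-1\}$ with $k$ elements is given. The condition is $e^{-g_jt}y_j\to0$ for all $j\in I$.

Section 3.2 shows that these spaces do not depend on $\kappa$, have dimensions $k$ and $n-k$, and locally have bases holomorphic in $E$. The *characteristic determinant* $\mathcal D(E)$ is the determinant of the $n$ vectors $y(0)$ of two such bases. Its zeros and their orders do not depend on the bases. It vanishes exactly when $\mathcal Y_+\cap\mathcal Y_-\neq\{0\}$.

**Theorem 2.4.** *All zeros of $\mathcal D$ are real, simple, and larger than $\inf q$.*

### 2.2. Part II: Bethe roots and PT-symmetric operators

Let $M>0$. The level $k$ version of (1.1) is
$$\prod_{j=0}^{n-1}(g_j-x\partial_x)\,\psi=(-1)^{k-1}x^n(x^{nM}-E)\,\psi,\qquad x>0.\tag{2.3}$$
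Take a holomorphic basis of the $k$-dimensional space of solutions that are $O\big(e^{-\kappa x^{M+1}/(M+1)}\big)$ at infinity, where $\kappa\in J_k$. Expand it in the Frobenius solutions $\chi_j\sim x^{g_j}$ at the origin. Let $Q_I$ be the $k\times k$ minor of the coefficient matrix with columns $I$, and set $Q^{(k)}=Q_{\{0,\dots,k-1\}}$.

For resonant exponents, where some $\chi_j$ may not exist, $Q^{(k)}$ means the determinant $\mathcal D$ of case (F). Section 4.1 matches these definitions with [DDT1].

**Theorem 2.5 (Reality conjecture).** *Let $n\geq2$, $M>0$ and $1\le k\le n-1$.*

*(a) If $g_0\le\dots\le g_{n-1}$ and $g_{k-1}<g_k$, then all zeros of $Q^{(k)}$ are positive and simple.*

*(b) If $g_0<\dots<g_{n-1}<g_0+n$, then the same holds for each of the $\binom nk$ functions $Q_I$.*

Both parts include the untwisted case $g_j=j$.

For the second application let $p=-i\partial_x$. An eigenfunction of $V(p)+\Psi(ix)$ is a nonzero $\varphi\in L^2(\mathbb R)$ whose Fourier transform $\psi(t)=\int e^{-itx}\varphi(x)\,dx$ satisfies
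$$\Psi(-\partial_t)\psi+V(t)\psi=E\psi\tag{2.4}$$
in the sense of distributions.

**Theorem 2.6.** *Let $\Psi$ be a real polynomial of degree $n\ge2$ with only real zeros. If $n$ is even, assume that $\Psi(ix)$ has positive leading coefficient. Let $V$ be a continuous single well which is $C^1$ near $\pm\infty$, with $V\to+\infty$ and $V'=o(V^{1+1/n})$ there.*

*Then every eigenvalue of $V(p)+\Psi(ix)$ is real and larger than $\min V$. It has a one-dimensional eigenspace and is a simple zero of the characteristic determinant.*

Examples are $p^4+ix^3$, $\ 2\cosh p+ix^3$, $\ |p|^\alpha+ix^{2m+1}$ with $\alpha>0$ and $m\ge1$, and $p^2+x^4+ibx^3$ with $b$ real.

**Remark 2.7.** These theorems locate the eigenvalues and make no claim about their number. They also leave open the analogous conjecture for the other simple Lie algebras [DDMST, MRV], whose equations are in general not of the form (2.2).

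Section 3 proves Theorems 2.2 and 2.4. Section 4 derives Theorems 2.5 and 2.6 and compares them with earlier work.

## 3. Part I. Angular variation: proof of Theorems 2.2 and 2.4

### 3.1. One link at a time

For nonzero $a,b\in\mathbb C$, let $\angle(a,b)\in[0,\pi]$ be the angle between them. The *angular variation* of a sequence is obtained by deleting its zero terms and adding the angles between consecutive terms. By the triangle inequality, replacing a term by zero does not increase it.

**Lemma 3.1.** *Suppose that a term $v_j$ has nonzero terms somewhere on each side of it. Replacing $v_j$ by $v_j+cv_{j+1}$ or by $v_j+cv_{j-1}$, with $c\ge0$, does not increase the angular variation.*

*Proof.* By symmetry, consider $v_j'=v_j+cv_{j+1}$ with $c>0$. If $v_{j+1}=0$, nothing changes. If $v_j=0$, we insert a term parallel to its neighbour. If $v_j'=0$, we delete a term.

In the remaining case $v_j'$ lies on a shortest arc of directions from $v_j$ to $v_{j+1}$. If $b$ is the preceding nonzero term, then
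$$\angle(b,v_j')+\angle(v_j',v_{j+1})\le\angle(b,v_j)+\angle(v_j,v_j')+\angle(v_j',v_{j+1})=\angle(b,v_j)+\angle(v_j,v_{j+1}).\qquad\square$$

*Proof of Theorem 2.2.* We use two classical facts [Wh, Lo]. Invertible totally nonnegative matrices are dense among totally nonnegative ones. Each of them is a product of positive diagonal matrices and elementary matrices of the type in Lemma 3.1. Since having real spectrum is a closed condition, we may assume that $B$ is such a product.

Write $\operatorname{ang}$ for angular variation. Suppose that $Bv=-Dv$, where $v\ne0$, $D=\operatorname{diag}(q_j-E)$ and $E\notin\mathbb R$. Put $\theta_j=\arg(q_j-E)\in(-\pi,\pi)$. Let $v_r$ and $v_s$ be the first and last nonzero entries of $v$.

Border the vector with the fixed numbers $v_r$ and $v_s$, and apply Lemma 3.1 to each factor of $B$. This gives
$$\operatorname{ang}(v_r,Bv,v_s)\le\operatorname{ang}(v_r,v,v_s)=\operatorname{ang}(v).$$
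Since $Bv=-Dv$, it follows that
$$(\pi-|\theta_r|)+\operatorname{ang}(Dv)+(\pi-|\theta_s|)\le\operatorname{ang}(v)\le\operatorname{ang}(Dv)+\sum_{j=r}^{s-1}|\theta_{j+1}-\theta_j| .$$

The $\theta_j$ all have one sign, and $|\theta_j|$ is a decreasing function of $q_j$. So $|\theta_j|$ first rises and then falls. The inequality therefore says $2\pi\le2\max_{r\le j\le s}|\theta_j|$, which is false. $\square$

We now close the chain. Given $y\in\mathbb C^n\setminus\{0\}$ and $\theta\in\mathbb R$, extend $y$ to all integer indices by
$$y_{j+n}=\varepsilon e^{i\theta}y_j .$$
Let $\mathcal V_\theta(y)$ be the angular variation over one period. It has the following properties.

- It is unchanged if $y$ is multiplied by a nonzero scalar, or if its entries are multiplied by positive numbers.
- We have $|\mathcal V_\theta(y)-\mathcal V_{\theta'}(y)|\le|\theta-\theta'|$, since only one of the angles involves $\theta$.
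- It is continuous at vectors with no zero entry. It is lower semicontinuous in $(y,\theta)$ everywhere, since deleting the entries that vanish in the limit does not increase it.
- It does not increase under $y_j\mapsto y_j+cy_{j+1}$ for $c\geq0$ and $0\le j\le n-1$. The proof of Lemma 3.1 applies because $n\ge2$.

**Proposition 3.2.** *Let $w=|w|e^{i\theta}$ be continuous, with $\theta$ of bounded variation. If $y\neq0$ solves (2.2) and $s<t$, then*
$$\mathcal V_{\theta(s)}(y(s))\le\mathcal V_{\theta(t)}(y(t))+\operatorname{Var}_{[s,t]}\theta .$$

*Proof.* Divide $[s,t]$ into $N$ steps of length $h$. Start from $y(t)$ and move to the left. At the step beginning at $r$, use the twist $\theta(r)$ and perform these operations:

1. $y_j\mapsto y_j+hy_{j+1}$ for $j=0,\dots,n-2$;
2. $y_{n-1}\mapsto y_{n-1}+h|w(r)|\,y_n$, where $y_n=\varepsilon e^{i\theta(r)}y_0$;
3. $y_j\mapsto e^{-hg_j}y_j$ for all $j$.

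They are invertible and do not increase $\mathcal V_{\theta(r)}$. Changing the twist to $\theta(r-h)$ then costs at most $|\theta(r)-\theta(r-h)|$. So the final vector satisfies the asserted inequality in place of $y(s)$.

The matrix of one step is $1-hA(r)+O(h^2)$. Hence the final vector tends to $y(s)$ as $N\to\infty$, and lower semicontinuity finishes the proof. $\square$

### 3.2. The spaces $\mathcal Y_\pm$

We need a standard perturbation lemma (cf. [Co]).

**Lemma 3.3.** *Consider $dz/d\tau=(B+R(\tau,E))z$. Here $B$ is constant, and $R$ is continuous, holomorphic in $E$, and tends to $0$ as $\tau\to\infty$ locally uniformly in $E$. Suppose that no eigenvalue of $B$ has real part $\mu$. Let $\mathcal S$ be the spectral subspace for the eigenvalues with real part less than $\mu$.*

*(i) The solutions that are $O(e^{\mu\tau})$ form a space of dimension $\dim\mathcal S$, with local holomorphic bases. This space is unchanged when $\mu$ moves within the spectral gap.*

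*(ii) For every nonzero solution in it, $\operatorname{dist}(z(\tau)/|z(\tau)|,\mathcal S)\to0$.*

*(iii) Suppose that $z_0\equiv0$ implies $z\equiv0$ when $R=0$. Then all solutions satisfy $|z(\tau)|^2\le c\int_\tau^{\tau+1}|z_0|^2$ for large $\tau$, with $c$ independent of $\tau$.*

*Proof.* For (i) and (ii) we may take $\mu=0$. Let $P$ be the spectral projection onto $\mathcal S$. The bounded solutions on $[T,\infty)$ are the bounded solutions of
$$z(\tau)=e^{(\tau-T)B}\xi+\int_T^\tau e^{(\tau-\sigma)B}PRz\,d\sigma-\int_\tau^\infty e^{(\tau-\sigma)B}(1-P)Rz\,d\sigma,\qquad\xi=Pz(T).$$
The integral operator has norm $O(\delta_T)$, where $\delta_T=\sup_{\sigma\ge T}\|R\|$. For large $T$, the Neumann series gives one solution for each $\xi\in\mathcal S$, holomorphic in $E$. It also gives $|(1-P)z(T)|=O(\delta_T)|\xi|$, which is (ii). The spaces for different $\mu$ in the gap are nested and have equal dimension, so they coincide.

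For (iii), $\int_0^1|z_0|^2$ is a positive definite form in $z(0)$ when $R=0$. This persists when $R$ is small. $\square$

**Irregular ends.** Put $z_j=W^{-j}y_j$. Then (2.2) becomes
$$\frac{dz}{dS}=(-\mathsf C+R)z,\qquad(\mathsf Cz)_j=z_{j+1},\quad z_n=\varepsilon z_0 .\tag{3.1}$$
The entries of $R$ are $g_j/W-jW'/W^2$ and $\varepsilon E/q$, so $R\to0$.

The matrix $\mathsf C$ has the orthogonal eigenvectors $(e^{i\pi\nu j/n})_{j=0}^{n-1}$ with eigenvalues $e^{i\pi\nu/n}$, where $-n<\nu\le n$ and $\nu\equiv k-1\pmod 2$. Let $\mathcal S_{\rm low}$ be spanned by the $k$ eigenvectors with $|\nu|\le k-1$. Let $\mathcal S_{\rm high}$ be spanned by the other $n-k$, for which $|\nu|\ge k+1$. The real parts of the two groups of eigenvalues are separated by $J_k$.

Lemma 3.3 applies with $\tau=S$ and $\mathcal S=\mathcal S_{\rm low}$ at $+\infty$. In case (I) it applies with $\tau=-S$ and $\mathcal S=\mathcal S_{\rm high}$ at $-\infty$. By part (iii), the growth conditions on $\psi=z_0$ and on $z$ are equivalent.

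**Case (F).** Lemma 3.3 applies with $\tau=-t$ and $z=y$. Let $A_0$ be the bidiagonal matrix obtained from $A$ by setting $w=0$. Then $\mathcal S$ is the spectral subspace of $A_0$ for $g_k,\dots,g_{n-1}$.

**Case (R).** The functions $u_j=e^{-g_jt}y_j$ satisfy
$$u_j'=-c_ju_{j+1}\quad(0\le j\le n-1),\qquad u_n=\varepsilon e^{i\arg w}u_0 ,\tag{3.2}$$
where $c_j=e^{(g_{j+1}-g_j)t}$ for $j<n-1$ and $c_{n-1}=e^{(g_0-g_{n-1})t}|w|$. Near $-\infty$ all $c_j$ are positive and integrable. So every solution has a limit $u(-\infty)$. This limit can be prescribed freely, and it determines the solution as an entire function of $E$.

This proves the assertions made after Definition 2.3.

### 3.3. Angular variation at the two ends

**Lemma 3.4.** *For nonzero $z$, we have $\mathcal V_0(z)\le(k-1)\pi$ if $z\in\mathcal S_{\rm low}$, and $\mathcal V_0(z)\ge(k+1)\pi$ if $z\in\mathcal S_{\rm high}$.*

*Proof.* For a nonzero real vector $x$, let $N(x)$ be the number of sign changes per period of the sequence extended by $x_{j+n}=\varepsilon x_j$. Then $N(x)\equiv k-1\pmod2$.

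The set of $\phi\in[0,\pi)$ for which $\operatorname{Re}(e^{i\phi}a)$ and $\operatorname{Re}(e^{i\phi}b)$ have opposite signs has measure $\angle(a,b)$. Hence
$$\mathcal V_0(z)=\int_0^\pi N\big(\operatorname{Re}(e^{i\phi}z)\big)\,d\phi .$$
Both subspaces are invariant under complex conjugation. It therefore suffices to bound $N(x)$ for their real elements.

If $x\in\mathcal S_{\rm low}$, then $x_j=f(j)$ for a real function $f(s)=\sum_{|\nu|\le k-1}a_\nu e^{i\pi\nu s/n}$. Up to a nonvanishing factor, $f$ is a polynomial of degree at most $k-1$ in $e^{2\pi is/n}$. So $f$ has at most $k-1$ zeros per period, and $N(x)\le k-1$.

Now let $x\in\mathcal S_{\rm high}$, and suppose that $r=N(x)\le k-1$. Choose half-integers $s_1,\dots,s_r$ marking the sign changes in one period, and put
$$f(s)=\prod_{l=1}^r\sin\frac{\pi(s-s_l)}n .$$
Since $r\equiv k-1\pmod2$, the vector $(f(j))_j$ lies in $\mathcal S_{\rm low}$. The nonzero products $x_jf(j)$ all have the same sign, which contradicts orthogonality. By parity, $N(x)\ge k+1$. $\square$

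We now fix the phase of $w$. For $E\notin\mathbb R$, let $\theta=\arg(q-E)\in(-\pi,\pi)$. For real $E$, let $\theta=\pi$ on the closure of the interval $\{q<E\}$ and $\theta=0$ elsewhere.

In both cases $w=|w|e^{i\theta}$, the function $\theta$ has one sign, and $|\theta|$ first rises and then falls. Also $\theta(+\infty)=0$, and $\theta_-=\theta(-\infty)$ exists.

**Proposition 3.5.** *Let $y$ be a nonzero solution and $t\in\mathbb R$. If $y\in\mathcal Y_+$, then*
$$\mathcal V_{\theta(t)}(y(t))\le(k-1)\pi+\operatorname{Var}_{[t,\infty)}\theta .\tag{3.3}$$
*If $y\in\mathcal Y_-$, then*
$$\mathcal V_{\theta(t)}(y(t))\ge(k+1)\pi-|\theta_-|-\operatorname{Var}_{(-\infty,t]}\theta .\tag{3.4}$$

*Proof.* By Proposition 3.2, it suffices to obtain the bounds $(k-1)\pi$ and $(k+1)\pi-|\theta_-|$ in the limit along some sequence tending to the relevant end.

*The end $+\infty$.* Regard $z$ as a function of $S$. By Lemma 3.3 there are $S_m\to\infty$ such that $z(S_m)/|z(S_m)|\to z^*\in\mathcal S_{\rm low}$. For each fixed $\sigma$, equation (3.1) gives
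$$z(S_m+\sigma)/|z(S_m)|\to e^{-\sigma\mathsf C}z^*\in\mathcal S_{\rm low}.$$
Each entry of this limit is a nontrivial combination of distinct exponentials in $\sigma$. We can therefore choose $\sigma$ so that no entry vanishes. At such a vector $\mathcal V$ is continuous, and Lemma 3.4 gives the upper bound.

*Case (I).* Here $\theta_-=0$. The direction of $z$ has a limit point in $\mathcal S_{\rm high}$. Apply lower semicontinuity and Lemma 3.4.

*Case (F).* The direction of $y$ has a limit point $y^*$ in the spectral subspace of $A_0$ for $g_k,\dots,g_{n-1}$. By lower semicontinuity it suffices to bound $\mathcal V_{\theta_-}(y^*)$ from below.

The eigenvalues of $A_0$ are real. So, up to scalar factors, $e^{sA_0}y^*$ tends as $s\to-\infty$ to an eigenvector $v$ with eigenvalue $g\ge g_k$. Proposition 3.2, applied with $w=0$ and the constant twist $\theta_-$, and lower semicontinuity give
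$$\mathcal V_{\theta_-}(y^*)\ge\mathcal V_{\theta_-}(v).$$
Since $v_{j+1}=(g_j-g)v_j$, the entries $v_0,\dots,v_k$ are nonzero and alternate in direction. Deleting the other entries, we get
$$\mathcal V_{\theta_-}(v)\ge k\pi+\angle\big((-1)^k,\varepsilon e^{i\theta_-}\big)=(k+1)\pi-|\theta_-| .$$

*Case (R).* Say that $u_j$ has a direction $d_j$ if it is nonzero near $-\infty$ and $u_j/|u_j|\to d_j$. This holds whenever $u_j(-\infty)\ne0$. If $u_j(-\infty)=0$ and $u_{j+1}$ has a direction, then by (3.2)
$$u_j(t)=-\int_{-\infty}^tc_ju_{j+1}\,ds$$
has the opposite direction.

Go backwards around the chain, starting from an entry with nonzero limit. We find that all entries have directions, with $d_n=\varepsilon e^{i\theta_-}d_0$ and $d_j=-d_{j+1}$ for $j\in I$.

The indices in $I$ contribute $k\pi$ to the limit of $\mathcal V$. The product of $d_{j+1}/d_j$ over the other indices is $(-1)^k\varepsilon e^{i\theta_-}=-e^{i\theta_-}$. Those indices therefore contribute at least $\pi-|\theta_-|$. $\square$

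### 3.4. Proof of Theorem 2.4

**Step 1: the zeros are real.** If $\mathcal Y_+\cap\mathcal Y_-\ne\{0\}$, then (3.3) and (3.4) give
$$2\pi\le|\theta_-|+\operatorname{Var}_{\mathbb R}\theta=2\sup|\theta| .$$
If $E\notin\mathbb R$, then $\sup|\theta|=|\arg(\inf q-E)|<\pi$. If $E\le\inf q$, then $\theta\equiv0$. So every zero $E_0$ is real and larger than $\inf q$.

**Step 2: the eigenspace is one-dimensional.** Let $t_+$ be the right endpoint of $\{q<E_0\}$. The space $\mathcal Y_+\cap\mathcal Y_-$ is invariant under conjugation. If its dimension were at least two, it would contain a real solution $y\ne0$ with $y_0(t_+)=0$.

Let $s(t)$ be the number of sign changes in $y_0(t),\dots,y_{n-1}(t)$, with zeros deleted. For $\theta\in\{0,\pi\}$,
$$\pi s(t)\le\mathcal V_\theta(y(t))\le\pi(s(t)+1).$$
We have $|\theta_-|+\operatorname{Var}_{(-\infty,t_+]}\theta=\pi$. So (3.4) gives $\mathcal V_\pi(y(t_+))\ge k\pi$, and hence $s(t_+)\ge k-1$.

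Let $y_r(t_+)$ be the first nonzero entry, so that $r\ge1$. Then $y_{r-1}(t_+)=0$ and $y_{r-1}'(t_+)=-y_r(t_+)$. Just to the right of $t_+$, the entries $y_{r-1}$ and $y_r$ have opposite signs, while the entries that were nonzero keep their signs. Thus $s(t)\ge k$ there. But $\theta=0$ on $(t_+,\infty)$, so (3.3) gives $s(t)\le k-1$. This is a contradiction.

**Step 3: the zero is simple.** Choose an interval $[a,b]$ on which $q$ is $C^1$ and $q'>0$. For real $\eta\in C_c^1(a,b)$ and small real $\lambda$, the function $q+\lambda\eta$ is still a single well, and both ends are unchanged.

Let $T_\lambda(s,t)$ be the propagator from $t$ to $s$ of the perturbed system. Let $U$ and $Z$ be matrices whose columns are holomorphic bases of $\mathcal Y_+$ at $b$ and of $\mathcal Y_-$ at $a$. Up to a nonzero constant,
$$\mathcal D(E,\lambda)=\det\big[\,T_\lambda(a,b)U,\ Z\,\big],$$
and this is holomorphic near $(E_0,0)$.

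By Step 2, the matrix has rank $n-1$ at $(E_0,0)$. Its adjugate is a nonzero multiple of $v\xi^{T}$, where $v$ and $\xi$ are right and left null vectors. The vector $v$ corresponds to the eigenfunction $\psi$.

Put $\xi(t)^T=\xi^TT_0(a,t)$. This solves the adjoint system, and $\xi(t)^Ty(t)$ is the bilinear concomitant. Jacobi's formula and variation of constants give
$$\partial_\lambda\mathcal D(E_0,0)=\gamma\int_a^b\rho\,\eta\,\psi\,\xi_{n-1}\,dt,\qquad\gamma\ne0 .$$

The function $\psi$ vanishes on no interval. The same holds for $\xi_{n-1}$, because $\xi_{j-1}=\xi_j'+g_j\xi_j$ for $j\ge1$. So $\psi\,\xi_{n-1}\not\equiv0$ on $(a,b)$, and we can choose $\eta$ with $\partial_\lambda\mathcal D(E_0,0)\ne0$.

By the implicit function theorem, the zero set near $(E_0,0)$ is a graph $\lambda=h(E)$. The holomorphic function $h$ vanishes at $E_0$ to the same order $m$ as $\mathcal D(\cdot,0)$, and $m$ is finite by Step 1.

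Step 1 applied to $q+\lambda\eta$ shows that, near $E_0$, the value $h(E)$ is real only when $E$ is real. But $h^{-1}(\mathbb R)$ consists of $m$ analytic arcs crossing at $E_0$. Hence $m=1$. $\square$

## 4. Part II: the two models

### 4.1. Proof of Theorem 2.5

Put $x=e^t$. Then (2.3) is (2.1) with $\rho=e^{nt}$ and $q=e^{nMt}$. The potential is strictly increasing and $\inf q=0$. The end $+\infty$ is irregular, with $W=x^{M+1}$ and $S=x^{M+1}/(M+1)$. So $\mathcal Y_+$ is the space used to define $Q_I$.

In part (a), the end $-\infty$ is of type (F). When the Frobenius solutions exist, $\chi_k,\dots,\chi_{n-1}$ form a basis of $\mathcal Y_-$. Then $\mathcal D$ is $Q^{(k)}$ times the nonvanishing determinant of $\chi_0,\dots,\chi_{n-1}$. Theorem 2.4 gives (a).

In part (b), the inequality $g_{n-1}-g_0<n$ is the integrability condition in (R). It also excludes resonances, so $\chi_j=x^{g_j}(1+O(x^n))$, and the expansion may be differentiated termwise. For $\psi=\chi_j$ we obtain
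$$\lim_{x\to0}x^{-g_i}y_i=\delta_{ij}\prod_{l<j}(g_l-g_j).$$
Thus $\mathcal Y_-$ is spanned by the $\chi_j$ with $j\notin I$, and $\mathcal D$ is $Q_I$ times a nonvanishing factor. Theorem 2.4 gives (b). $\square$

It remains to match our functions with those of [DDT1], which are defined for $M>1/(n-1)$. That work uses the solution $y(x,E)$ of (1.1) that is entire in $E$ and behaves like a power of $x$ times $e^{-S}$ at infinity, in a sector containing $|\arg x|<\pi/(M+1)$. At level $k$ it uses the rotated solutions
$$y(\omega^{-l}x,\omega^{-nMl}E),\qquad\omega=e^{\frac{2\pi i}{n(M+1)}},\qquad l=-\tfrac{k-1}2,\ -\tfrac{k-3}2,\ \dots,\ \tfrac{k-1}2 .$$

Since $e^{-2\pi il}=(-1)^{k-1}$, these functions solve (2.3). On the positive axis they behave like a power of $x$ times $\exp(-e^{-2\pi il/n}S)$. They are therefore independent and lie in $\mathcal Y_+$, so they form a basis of it.

The level $k$ function is the leading coefficient of their Wronskian at $x=0$, with $E$ normalized by this symmetric choice of $l$. It is a nonzero constant multiple of the minor $Q_{\{0,\dots,k-1\}}$ in this basis.

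### 4.2. Proof of Theorem 2.6

Write $\Psi(s)=a\prod_{j=0}^{n-1}(s+g_j)$ with real $g_j$. Then (2.4) is (2.1) with $q=V$ and $\rho=1/|a|$, provided that $(-1)^k=\operatorname{sgn}a$. Distributional solutions of this equation are classical.

For even $n$, the hypothesis on $\Psi$ allows $k=n/2$. For odd $n\ge3$, exactly one of $k=(n\pm1)/2$ has the required parity. In every case $1\le k\le n-1$ and $k-1<n/2<k+1$. Hence $0\in J_k$.

Both ends are irregular. We claim that near each end, the square integrable solutions are exactly those in $\mathcal Y_\pm$. Put $\tau=\pm S$, so that $\tau\to+\infty$.

Since $0$ lies in the open spectral gap, solutions in $\mathcal Y_\pm$ decay exponentially in $\tau$. They are square integrable because $|dt|=d\tau/W$ and $W\to\infty$.

Conversely, $W'=o(W^2)$ gives $W=e^{o(\tau)}$. If $\psi$ is square integrable in $t$, it follows that
$$\int_\tau^{\tau+1}|z_0|^2\le e^{o(\tau)} .$$
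By Lemma 3.3(iii), $z=O(e^{\delta\tau})$ for every $\delta>0$. For small $\delta$ this places $\psi$ in $\mathcal Y_\pm$, which proves the claim.

The eigenvalues are thus the zeros of $\mathcal D$ in case (I), and the eigenspaces are $\mathcal Y_+\cap\mathcal Y_-$. Theorem 2.4 and Step 2 of its proof give the result. $\square$

### 4.3. Comparison with [DDT2, Sh1, Sh2, Sh3], PT-symmetric oscillators

For $V(p)=p^2$, reality is known for the cubic oscillator [DDT2], for polynomial potentials with sign conditions on the coefficients and particular Stokes sectors [Sh1], and for monomials [Sh2]. For general PT-symmetric polynomial potentials, all but finitely many eigenvalues are real [Sh3]. These works depend on the equation being of second order.

Theorem 2.6 covers all eigenvalues for real-rooted $\Psi$, and it allows the kinetic term to be changed. For $p^2+ix^3$ it gives a proof that uses no functional relation.

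The hypothesis on $\Psi$ cannot simply be dropped. The operator $p^2+ix^3+i\beta x$ has $\Psi(s)=-s(s^2-\beta)$, which is real-rooted exactly for $\beta\ge0$. Non-real eigenvalues do occur for sufficiently negative $\beta$ [DTr].

### 4.4. Comparison with classical oscillation theory

For real weights of one sign, reality and simplicity of such spectra belong to the theory of Kellogg, Gantmacher and Krein [GK, Ka]. Counting sign changes along the chain (2.2) is also classical for real coefficients [El, MPS]. The identity used in Lemma 3.4, which expresses an angle as an average of sign changes, is the Crofton formula familiar from the theory of total curvature [Mi].

Those results do not apply directly when the potential is additive, because $q-E$ changes sign for real $E$ and has varying phase for complex $E$. The additional step is Proposition 3.2, which lets the twist follow that phase at a cost equal to its variation.

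## References

- [BB] C. M. Bender, S. Boettcher, Real spectra in non-Hermitian Hamiltonians having PT symmetry, *Phys. Rev. Lett.* 80 (1998).
- [BeBo] M. Bertola, T. Bothner, Universality conjecture and results for a model of several coupled positive-definite matrices, *Comm. Math. Phys.* 337 (2015); arXiv:1407.2597.
- [BHK] V. Bazhanov, A. Hibberd, S. Khoroshkin, Integrable structure of $W_3$ conformal field theory, quantum Boussinesq theory and boundary affine Toda theory, *Nucl. Phys. B* 622 (2002).
- [BLZ] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, Spectral determinants for Schrödinger equation and Q-operators of conformal field theory, *J. Stat. Phys.* 102 (2001).
- [Co] W. A. Coppel, *Dichotomies in Stability Theory*, Lecture Notes in Math. 629, Springer, 1978.
- [DDMST] P. Dorey, C. Dunning, D. Masoero, J. Suzuki, R. Tateo, Pseudo-differential equations, and the Bethe ansatz for the classical Lie algebras, *Nucl. Phys. B* 772 (2007).
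- [DDT1] P. Dorey, C. Dunning, R. Tateo, Differential equations for general $SU(n)$ Bethe ansatz systems, *J. Phys. A* 33 (2000).
- [DDT2] P. Dorey, C. Dunning, R. Tateo, Spectral equivalences, Bethe ansatz equations, and reality properties in PT-symmetric quantum mechanics, *J. Phys. A* 34 (2001).
- [DT1] P. Dorey, R. Tateo, Anharmonic oscillators, the thermodynamic Bethe ansatz and nonlinear integral equations, *J. Phys. A* 32 (1999).
- [DT2] P. Dorey, R. Tateo, Differential equations and integrable models: the $SU(3)$ case, *Nucl. Phys. B* 571 (2000).
- [DTr] E. Delabaere, D. T. Trinh, Spectral analysis of the complex cubic oscillator, *J. Phys. A* 33 (2000).
- [El] U. Elias, *Oscillation Theory of Two-Term Differential Equations*, Kluwer, 1997.
- [GK] F. R. Gantmacher, M. G. Krein, *Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems*, AMS Chelsea, 2002.
- [Ka] S. Karlin, *Total Positivity*, Stanford University Press, 1968.
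- [Lo] C. Loewner, On totally positive matrices, *Math. Z.* 63 (1955).
- [Mi] J. Milnor, On the total curvature of knots, *Ann. of Math.* 52 (1950).
- [MPS] J. Mallet-Paret, H. L. Smith, The Poincaré–Bendixson theorem for monotone cyclic feedback systems, *J. Dynam. Differential Equations* 2 (1990).
- [MRV] D. Masoero, A. Raimondo, D. Valeri, Bethe ansatz and the spectral theory of affine Lie algebra-valued connections I, *Comm. Math. Phys.* 344 (2016).
- [Sh1] K. C. Shin, On the reality of the eigenvalues for a class of PT-symmetric oscillators, *Comm. Math. Phys.* 229 (2002).
- [Sh2] K. C. Shin, The potential $(iz)^m$ generates real eigenvalues only, under symmetric rapid decay boundary conditions, *J. Math. Phys.* 46 (2005).
- [Sh3] K. C. Shin, Eigenvalues of PT-symmetric oscillators with polynomial potentials, *J. Phys. A* 38 (2005).
- [Su] J. Suzuki, Functional relations in Stokes multipliers and solvable models related to $U_q(A_n^{(1)})$, *J. Phys. A* 33 (2000).
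- [Wh] A. Whitney, A reduction theorem for totally positive matrices, *J. Analyse Math.* 2 (1952).
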